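\documentclass[11pt,twoside,a4paper]{amsart}

\usepackage{amsfonts,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\tp}{\tilde{p}}

\numberwithin{equation}{section}

\begin{document}

\title[Ricci curvature and absolutely continuous spectrum]{Presence and absence of absolutely continuous spectrum on manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Helmholtz equation
\[
-\Delta u-\zeta^{2}u=f
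\]
on a complete noncompact $n$-manifold with nonnegative Ricci curvature. The spectrum of the Laplacian is known to be $[0,\infty)$, and we decide whether it must have an absolutely continuous part. If the volume growth is Euclidean, we prove an explicit entropy estimate for the spectral density, and we show that the absolutely continuous part of the Laplacian is unitarily equivalent to the Laplacian of $\R^{n}$. No condition on the sectional curvature is needed. Absolutely continuous spectrum also fills the half-line if the volume growth is linear. In general the answer is negative: for every $n\geq 4$ we construct a complete metric of positive Ricci curvature on $\R^{n-2}\times S^{2}$ whose spectrum is purely singular.
\end{abstract}


\maketitle

\section{Introduction}

Let $(M,g)$ be a complete, connected, noncompact Riemannian manifold of dimension $n\geq 2$, and consider the Helmholtz equation
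\begin{equation}\label{helm}
-\Delta u-\zeta^{2}u=f,\qquad \Im\zeta>0,
\end{equation}
under the assumption
\begin{equation}\label{ric}
\Ric\geq 0.
\end{equation}
The behavior of $u$ as $\Im\zeta\to0$ is governed by the spectral type of the self-adjoint operator $H=-\Delta$ in $L^{2}(M)$. The question addressed here is whether (\ref{ric}) forces $H$ to have absolutely continuous spectrum.

The subject starts with a conjecture of Yau (see \cite[Chapter VIII]{SY}): if the sectional curvature is nonnegative, then the spectrum is $[0,\infty)$ and contains no eigenvalue. Escobar \cite{E} and Escobar and Freire \cite{EF} obtained positive results for manifolds with a pole, under additional conditions. In 1997, Wang \cite{W} proved that (\ref{ric}) alone gives $\sigma(H)=[0,\infty)$; see \cite{LZ}, \cite{CL} for extensions. These three papers identify the spectrum as a set and say nothing about its type.

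Much less is known about the type. The results of Donnelly and Garofalo \cite{DG}, Donnelly \cite{D2}, Kumura \cite{K} and Ito and Skibsted \cite{IS} require pointwise control of the Hessian of an exhaustion function. Under (\ref{ric}), Donnelly \cite{D1}, \cite{D2} obtained such control when the volume growth is Euclidean and the curvature tensor decays quadratically. In the opposite direction, the second half of Yau's conjecture has just been disproved in \cite{Em}. Embedded eigenvalues are of course compatible with absolutely continuous spectrum on the whole half-line. As far as we know, it has remained open whether the absolutely continuous spectrum can disappear under (\ref{ric}), even if the volume growth is Euclidean.

We use a device from the study of the Helmholtz equation with a variable index of refraction by Zubeldia \cite{Z}, which builds on Saito \cite{S} and on Perthame and Vega \cite{PV}. It is to arrange the multiplier identities into a Sommerfeld square whose phase solves the eikonal equation. This yields the weighted resolvent bound used in our positive results. The proof of the counterexample resembles \cite{Z} in combining symmetric and antisymmetric Morawetz multipliers that are not radial but follow the angular structure of the medium. This gives an energy estimate whose errors are controlled by a bound of Morrey--Campanato type.

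We need some notation. Fix $o\in M$, let $r=d(o,\cdot)$, and let $V(s)$ be the volume of $\{r\leq s\}$. The asymptotic volume ratio is
\[
\theta=\lim_{s\to\infty}\frac{nV(s)}{|S^{n-1}|s^{n}}\in[0,1].
\]
We write $\mu_{f}$ for the spectral measure of $H$ associated with $f\in L^{2}(M)$, and $\mu_{f}'$ for the density of its absolutely continuous part. The Euclidean density of states and the Poisson kernel are
\[
\varrho(\lambda)=\frac{|S^{n-1}|}{2(2\pi)^{n}}\lambda^{\frac n2-1},\qquad \mathcal{P}_{\kappa}(k)=\frac{\kappa}{\pi(k^{2}+\kappa^{2})}.
\]

Our first result concerns Euclidean volume growth.

\begin{thm}\label{thmA}
Assume (\ref{ric}) and $\theta>0$. Let $f\in L^{2}(M)$ be nonnegative and supported in $\{r\leq R\}$, with $\int f=1$. Then for every $\kappa>0$
\begin{equation}\label{entropy}
\int_{\R}\log\frac{\mu_{f}'(k^{2})}{\varrho(k^{2})}\,\mathcal{P}_{\kappa}(k)\,dk\geq\log\theta-4\kappa R.
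\end{equation}
Moreover, the absolutely continuous spectrum of $H$ has infinite multiplicity at almost every $\lambda>0$. Hence the absolutely continuous part of $H$ is unitarily equivalent to $-\Delta$ in $L^{2}(\R^{n})$.
\end{thm}

In $\R^{n}$ the left side of (\ref{entropy}) is at most $0$, so the inequality becomes an equality as $R\to0$. The theorem applies, for example, to Ricci-flat metrics with Euclidean volume growth and singular tangent cone at infinity, such as that of \cite{Li}, whose curvature does not decay quadratically.

The method also covers the slowest volume growth allowed by (\ref{ric}).

\begin{thm}\label{thmB}
Assume (\ref{ric}) and $V(s)\leq Cs$ for $s\geq1$. If $f\in L^{2}(M)$ is nonnegative, nonzero and compactly supported, then
\[
\int_{\R}\log\mu_{f}'(k^{2})\,\mathcal{P}_{1}(k)\,dk>-\infty .
\]
In particular, $\mu_{f}'(\lambda)>0$ for almost every $\lambda>0$.
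\end{thm}

The passage from one value of an analytic function in the upper half-plane to an entropy bound on the real axis is taken from the sum rule of Deift and Killip \cite{DK} and, above all, from Denisov's work on multidimensional Schr\"odinger operators \cite{De1}, \cite{De2}. Here we use that the distance function solves the eikonal equation exactly, so that the required upper bound holds on every complete manifold. The lower bound comes from comparison geometry.

Between the two extreme growth rates the conclusion can fail completely.

\begin{thm}\label{thmC}
For every $n\geq4$ there is a smooth complete metric on $\R^{n-2}\times S^{2}$ with $\Ric>0$ such that $H$ has no absolutely continuous spectrum. Its spectrum is therefore $[0,\infty)$ and purely singular.
\end{thm}

The mechanism is as follows. The factor $S^{2}$ repeatedly shrinks far below the wavelength, and only waves that are constant on $S^{2}$ can cross these necks. Between two necks, $S^{2}$ grows to radius comparable to $\sqrt r$. There a small oscillation of its shape, too slow to spoil the sign of $\Ric$, converts the constant mode into a spherical harmonic of degree one. A wave that has crossed one neck is thus turned back by the next.

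Several ingredients have precedents. Collapsing fibers in positive Ricci curvature go back to Nabonnand \cite{N}, and slowly varying cross sections were used by Colding and Naber \cite{CN}. The conversion is the resonant transition of a two-level system, treated by averaging. The exclusion of absolutely continuous spectrum by a sequence of almost opaque barriers is due to Simon and Spencer \cite{SS}. For potentials in $\R^{n}$, Becker and Yang \cite{BY} recently removed the absolutely continuous spectrum by means of lenses, disproving Simon's $L^{2}$ conjecture. The difficulty in our setting is to build the barriers within the constraint (\ref{ric}).

\begin{remark}
We do not settle the case of intermediate volume growth in dimensions $2$ and $3$, or under nonnegative sectional curvature. Nor do we claim that the singular spectrum is empty in Theorems \ref{thmA} and \ref{thmB}.
\end{remark}

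Section \ref{seceik} derives a general entropy inequality from the eikonal equation, and Section \ref{secent} applies it to prove Theorems \ref{thmA} and \ref{thmB}. The metric of Theorem \ref{thmC} is constructed in Section \ref{secmet}, and its spectrum is studied in Section \ref{secen}. The multiplier identities on which the proofs rest are collected in the Appendix.

\subsection*{Notation}
The letters $C$ and $c$ denote positive constants that may change from line to line. The norm and inner product of $L^{2}(M)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$, and those of $L^{2}(S^{2})$ are $|\cdot|$ and $(\cdot,\cdot)$. Inner products are antilinear in the first argument. We write $[A,B]=AB-BA$ and $\{A,B\}=AB+BA$.

\section{The eikonal equation and an entropy inequality}\label{seceik}

In this section $M$ is any complete manifold. The only geometric fact used is that $|\nabla r|=1$ almost everywhere.

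\begin{lem}\label{lemweight}
Let $f\in L^{2}(M)$ have compact support. Let $\kappa\geq0$, $\eta>0$, $\Im\zeta=\kappa+\eta$ and $u=(H-\zeta^{2})^{-1}f$. Then
\begin{equation}\label{weight}
\eta\int e^{2\kappa r}\left(|\nabla u|^{2}+|\zeta u|^{2}\right)\leq|\zeta|\int e^{2\kappa r}|f||u|,
\end{equation}
and consequently
\begin{equation}\label{weight2}
\|e^{\kappa r}u\|\leq\frac{1}{\eta|\zeta|}\|e^{\kappa r}f\|.
\end{equation}
\end{lem}

\begin{proof}
Use identity (\ref{square}) with $\rho=\min(r,L)$. Its second integral, which contains the Sommerfeld square, is nonnegative. Discard it and let $L\to\infty$. This gives (\ref{weight}), and (\ref{weight2}) follows by the Cauchy--Schwarz inequality.
\end{proof}

Let $f_{1},\dots,f_{N}\in L^{2}(M)$ be supported in $\{r\leq R\}$. Let $\mu$ be the matrix-valued measure with entries $\langle f_{l},\one_{(\cdot)}(H)f_{m}\rangle$, and let $\mu'$ be the density of its absolutely continuous part. For $\eta>0$ and $\Im k>-\eta$, set
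\[
F_{l}(k)=\eta^{1/2}e^{-ikr}\left(H-(k+i\eta)^{2}\right)^{-1}f_{l},\qquad
\Gamma_{\eta}(k)=\big(\langle F_{l}(k),F_{m}(k)\rangle\big)_{l,m}.
\]

\begin{pro}\label{proent}
For every $\kappa>0$,
\begin{equation}\label{general}
\int_{\R}\log\det\left(\frac{\pi\mu'(k^{2})}{2|k|}\right)\mathcal{P}_{\kappa}(k)\,dk
\geq\limsup_{\eta\to0}\log\det\Gamma_{\eta}(i\kappa)-2N\kappa R,
\end{equation}
and the positive part of the integrand is integrable.
\end{pro}

\begin{proof}
If $r$ is replaced by $\min(r,L)$, then $F_{l}$ is holomorphic in $\Im k>-\eta$ with values in $L^{2}(M)$. By (\ref{weight2}) these approximations are locally bounded uniformly in $L$, and they converge to $F_{l}$ by dominated convergence. So $F_{l}$ is holomorphic in $\Im k>-\eta$. Again by (\ref{weight2}), $\|e^{ikR}F_{l}(k)\|\leq\eta^{-3/2}\|f_{l}\|$ for $\Im k\geq0$.

Therefore $e^{iNkR}F_{1}\wedge\dots\wedge F_{N}$ is holomorphic near the closed upper half-plane and bounded on it. The logarithm of its norm is subharmonic and bounded above, whence
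\begin{equation}\label{jensen}
\log\det\Gamma_{\eta}(i\kappa)-2N\kappa R\leq\int_{\R}\log\det\Gamma_{\eta}(k)\,\mathcal{P}_{\kappa}(k)\,dk.
\end{equation}

For real $k$ the factor $e^{-ikr}$ is unimodular. With $\zeta=k+i\eta$ we get
\[
\Gamma_{\eta}(k)=\int\frac{\eta\,d\mu(\lambda)}{|\lambda-\zeta^{2}|^{2}}.
\]
This is $\pi/(2|k|)$ times the Poisson integral of $\mu$ at the point $k^{2}-\eta^{2}+2i|k|\eta$. By Fatou's theorem on nontangential limits, it tends to $\pi\mu'(k^{2})/(2|k|)$ for almost every $k$. Moreover, from
\[
\frac{\zeta}{\lambda-\zeta^{2}}=\frac12\left(\frac{1}{\sqrt\lambda-\zeta}-\frac{1}{\sqrt\lambda+\zeta}\right)
\]
we obtain $\int_{\R}k^{2}\tr\Gamma_{\eta}(k)\,dk\leq\pi\sum_{l}\|f_{l}\|^{2}$. Since
\[
\log_{+}\det\Gamma_{\eta}\leq N\log_{+}(k^{2}\tr\Gamma_{\eta})+2N\log_{+}|k|^{-1},
\]
the positive parts of the integrands in (\ref{jensen}) are bounded in $L^{2}(\mathcal{P}_{\kappa}dk)$, and so are uniformly integrable. We let $\eta\to0$, using Vitali's theorem for the positive parts and Fatou's lemma for the negative parts.
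\end{proof}

\section{The entropy estimate. Proof of Theorems \ref{thmA} and \ref{thmB}}\label{secent}

It remains to bound $\Gamma_{\eta}(i\kappa)$ from below. We use the following known consequences of (\ref{ric}).

\begin{itemize}
\item[(C1)] (Bishop--Gromov.) We have $V'(s)\geq\theta|S^{n-1}|s^{n-1}$ for almost every $s$, and every ball of radius $D$ has volume at least $\theta|S^{n-1}|D^{n}/n$.

\item[(C2)] (Cheeger--Yau \cite{CY}.) The heat kernel is at least $(4\pi t)^{-n/2}e^{-d(x,y)^{2}/4t}$. Hence the kernel of $(H+\kappa^{2})^{-1}$ is at least $\Gc_{\kappa}(d(x,y))$, where $\Gc_{\kappa}(s)=\kappa^{n-2}\Gc_{1}(\kappa s)$ is the Euclidean Green function. It is positive and decreasing, and
\[
\Gc_{1}(s)\sim\tfrac12(2\pi s)^{-\frac{n-1}{2}}e^{-s}\qquad(s\to\infty).
\]

\item[(C3)] (Abresch--Gromoll \cite{AG}; Toponogov's theorem if $n=2$.) For each $D$ there is $s_{0}(D)$ with the following property. If $x$ is within distance $D$ of a minimal geodesic from $o$ to $y$, and $r(x),d(x,y)\geq s_{0}(D)$, then $r(x)+d(x,y)-r(y)\leq1$.

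\item[(C4)] (Cheeger--Gromoll \cite{CG}.) The Busemann function $b$ of a ray from $o$ satisfies $|b|\leq r$, $|\nabla b|=1$ almost everywhere, and $\Delta b\geq0$ in the weak sense.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thmA}]
\textbf{Step 1.} We prove (\ref{entropy}). Take $N=1$ and $u=(H+(\kappa+\eta)^{2})^{-1}f$. By (C2), $u\geq\Gc_{\kappa+\eta}(r+R)$. Then (C1) gives
\[
\Gamma_{\eta}(i\kappa)=\eta\int e^{2\kappa r}u^{2}\geq\theta|S^{n-1}|\,\eta\int_{0}^{\infty}e^{2\kappa s}\Gc_{\kappa+\eta}(s+R)^{2}s^{n-1}ds.
\]
Letting $\eta\to0$ and using the asymptotics of $\Gc_{1}$, we find
\[
\liminf_{\eta\to0}\Gamma_{\eta}(i\kappa)\geq\theta e^{-2\kappa R}\,\frac{|S^{n-1}|\kappa^{n-3}}{8(2\pi)^{n-1}}.
\]
On the other hand,
\[
\frac{\pi\varrho(k^{2})}{2|k|}=\frac{|S^{n-1}||k|^{n-3}}{8(2\pi)^{n-1}},\qquad\int_{\R}\log|k|\,\mathcal{P}_{\kappa}(k)\,dk=\log\kappa.
\]
Thus (\ref{entropy}) follows from (\ref{general}).

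\textbf{Step 2.} For the multiplicity we take $\kappa=1$ and $\eta\leq1$, and we compare the norm and the trace of a Gram matrix. Let $D\geq1$, $t=s_{0}(D+1)+D+1$ and $X=\{|r-t|\leq D\}$. Up to a null set, partition $X$ into finitely many sets $X_{l}$ of positive volume $|X_{l}|$ and diameter at most $1$. Put
\[
f_{l}=|X_{l}|^{-1/2}e^{-r}\one_{X_{l}},
\]
so that the functions $e^{r}f_{l}$ are orthonormal.

Let $f$ be supported in $X$ and $u=(H+(1+\eta)^{2})^{-1}f$. Apply (\ref{weight2}) with $1-1/D$ and $\eta+1/D$ in place of $\kappa$ and $\eta$. Since $e^{r/D}$ varies by a factor of at most $e^{2}$ on $X$, we get $\|\one_{X}e^{r}u\|\leq e^{2}D\|e^{r}f\|$. Inserting this in (\ref{weight}) with $\kappa=1$ gives $\eta\|e^{r}u\|^{2}\leq e^{2}D\|e^{r}f\|^{2}$. Hence
\begin{equation}\label{normG}
0\leq\Gamma_{\eta}(i)\leq e^{2}D.
\end{equation}

\textbf{Step 3.} Let $u_{l}=(H+(1+\eta)^{2})^{-1}f_{l}$. Given $y$ with $r(y)\geq3t$, let $x_{y}$ be the point at distance $t$ from $o$ on a minimal geodesic from $o$ to $y$. The ball $B(x_{y},D)$ lies in $X$. If $X_{l}$ meets this ball, then (C3) gives
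\[
d(x,y)\leq r(y)-r(x)+1\leq r(y)\qquad\text{for all }x\in X_{l}.
\]
For such $l$, (C2) yields
\[
u_{l}(y)\geq c|X_{l}|^{1/2}r(y)^{-\frac{n-1}{2}}e^{-(1+\eta)r(y)},
\]
where $c$ depends only on $n$. We square, sum over these $l$, and integrate in $y$. Using both parts of (C1),
\begin{equation}\label{traceG}
\tr\Gamma_{\eta}(i)\geq c\,\theta^{2}D^{n}\,\eta\int_{3t}^{\infty}e^{-2\eta s}ds\longrightarrow\frac c2\theta^{2}D^{n}\qquad(\eta\to0).
\end{equation}

By (\ref{normG}), $\Gamma_{\eta}(i)$ converges along some sequence $\eta\to0$. By (\ref{normG}) and (\ref{traceG}), the limit has rank $N\geq c\theta^{2}D^{n-1}$. Being positive semidefinite, it has a positive principal minor of order $N$. Apply Proposition \ref{proent} to the corresponding $N$ functions $f_{l}$. We obtain $\det\mu'(\lambda)>0$ for almost every $\lambda>0$, so the absolutely continuous spectrum has multiplicity at least $N$ almost everywhere on $(0,\infty)$. As $D$ is arbitrary and $n\geq2$, the multiplicity is infinite. The same is true of $-\Delta$ in $\R^{n}$, and the unitary equivalence follows.
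\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $0<\eta<1/2$, $u=(H+(1+\eta)^{2})^{-1}f\geq0$ and $\Phi=e^{(1-\eta)b}$. By (C4), $\Delta\Phi\geq(1-\eta)^{2}\Phi$ weakly. The volume bound gives $\|e^{-\eta r}\|^{2}\leq C/\eta$. Together with (\ref{weight}), this shows that $(u+|\nabla u|)(\Phi+|\nabla\Phi|)$ is integrable. We may therefore test the equation for $u$ with $\Phi$, after inserting and removing a cutoff, and obtain
\[
\int f\Phi\leq\left((1+\eta)^{2}-(1-\eta)^{2}\right)\int u\Phi\leq4\eta\|e^{r}u\|\,\|e^{-\eta r}\|\leq C\,\Gamma_{\eta}(i)^{1/2}.
\]
The left side is at least $\int fe^{-r}>0$. Proposition \ref{proent} with $N=1$ and $\kappa=1$ completes the proof.
\end{proof}

\section{The metric}\label{secmet}

Let $q=n-3\geq1$ and $M=\R^{q+1}\times S^{2}$. We denote by $z$ the radial variable of $\R^{q+1}$ and by $\omega=(\omega_{1},\omega_{2},\omega_{3})$ a point of $S^{2}$. The metric has the form
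\begin{equation}\label{metric}
g=dz^{2}+W^{2}g_{S^{2}}+h(z)^{2}g_{S^{q}},\qquad W=\frac{w(z)}{1+\sigma(z)\omega_{3}}.
\end{equation}

Fix a real function $\beta\in C_{c}^{\infty}((0,1))$ with $\int\beta=\sqrt3\pi/4$. Fix also numbers $k_{j}>0$ and a nonincreasing sequence $\delta_{j}\to0$ such that
\begin{equation}\label{cover}
\text{every $\lambda>0$ satisfies $|\lambda-k_{j}^{2}|\leq\delta_{j}^{2}/4$ for infinitely many $j$.}
\end{equation}
For instance, for $N=N_{0},N_{0}+1,\dots$ we may list finitely many pairs $(k_{j},\delta_{j})$ with $\delta_{j}=1/N$ that cover $[1/N,N]$ in this sense. Thus $\delta_{1}$ can be taken as small as we wish.

\begin{pro}\label{promet}
If $\delta_{1}$ is small enough, there are functions $w,h,\sigma$ for which (\ref{metric}) is a smooth complete metric with $\Ric>0$, and disjoint intervals
\[
\Nc_{j}=[z_{j}-2,z_{j}+3],\qquad\Cc_{j}=[Z_{j},e^{1/\delta_{j}}Z_{j}],
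\]
placed in $(2,\infty)$ in the order $\Nc_{1},\Cc_{1},\Nc_{2},\Cc_{2},\dots$, such that:
\begin{itemize}
\item[(i)] $z_{j}\geq\delta_{j}^{-3}$, the function $h$ is increasing, and $h(z_{j})\geq\delta_{j}^{-1}$;
\item[(ii)] $w\leq\delta_{j}$ on $\Nc_{j}$;
\item[(iii)] $\sigma=0$ outside $\bigcup_{j}\Cc_{j}$, and on $\Cc_{j}$
\[
w^{2}=\frac{z}{2k_{j}},\qquad\sigma=2\delta_{j}\beta(\delta_{j}s)\cos2s,\qquad s=\log\frac{z}{Z_{j}};
\]
\item[(iv)] the functions $p=zw'/w$, $a=zh'/h$, $zp'$ and $za'$ are bounded on $[2,\infty)$.
\end{itemize}
\end{pro}

\begin{proof}
For $z\leq3$ we take $\sigma=0$ and $w=w_{0}$, a small constant. We take for $h$ a smooth odd function with $h'(0)=1$, $h'''(0)<0$, $h''<0$ on $(0,3]$, and $h=\sqrt z$ on $[2,3]$. In this region $g$ is a product of two metrics of positive curvature.

For $z\geq2$ we prescribe $p$ and $a$, which determine $w$ and $h$. Initially $(p,a)=(0,1/2)$. A dot denotes the derivative with respect to $\log z$, which we call time, and we put $\gamma=\dot a/a$.

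\textbf{Step 1.} Let $\tp=z\partial_{z}\log W$, and let $K$ be the Gauss curvature of $(1+\sigma\omega_{3})^{-2}g_{S^{2}}$. Let $X$ and $U$ be unit vectors tangent to $S^{2}$ and $S^{q}$. The Gauss, Codazzi and warped product formulas give
\begin{align*}
z^{2}\Ric(\partial_{z},\partial_{z})&=2(\tp-\tp^{2}-\dot{\tp})+qa(1-a-\gamma),\\
z^{2}\Ric(U,U)&=a(1-a-\gamma-2\tp)+(q-1)z^{2}h^{-2}(1-h'^{2}),\\
\Ric(X,X)&=Kw^{-2}-z^{-2}(\dot{\tp}+2\tp^{2}-\tp+qa\tp),\\
\Ric(\partial_{z},X)&=-z^{-1}X\tp,
\end{align*}
and the remaining mixed components vanish.

\textbf{Step 2.} We require
\[
0<a\leq\tfrac12,\qquad-1\leq\gamma\leq\tfrac1{20},\qquad|\dot p|\leq\tfrac1{100},
\]
and that at each time at least one of the following holds:
\[
\text{(a) }a=\tfrac12,\ \gamma=0,\ -\tfrac1{10}\leq p\leq\tfrac15;\qquad
\text{(b) }p=\tfrac15;\qquad
\text{(c) }\gamma=-1,\ \tfrac15\leq p\leq\tfrac35.
\]
These requirements imply (iv). Since $z^{2}h''/h=-a(1-a-\gamma)<0$, they also imply $0<h'<1$. Since $p<1$, we have $w/z\leq w_{0}/2$.

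Suppose first that $\sigma$ vanishes, so that $\tp=p$ and $K=1$. Then $z^{2}\Ric(\partial_{z},\partial_{z})$ is at least $1/100$ in case (a), and at least $3/10$ in cases (b) and (c). In all three cases $1-a-\gamma-2p\geq1/20$, so $\Ric(U,U)>0$. For $w_{0}$ small, $\Ric(X,X)\geq\frac34w^{-2}$. Thus $\Ric>0$.

On $\Cc_{j}$ we shall be in case (c), with $p=1/2$ and $\sigma$ as in (iii). There $\tp-\frac12$, $\dot{\tp}$, $K-1$ and $wX\tp$ are $O(\delta_{1})$, with a constant depending only on $\beta$. For $\delta_{1}$ small we conclude that $\Ric(U,U)>0$ and
\[
\Ric(\partial_{z},\partial_{z})\geq\frac{1}{4z^{2}},\qquad\Ric(X,X)\geq\frac{1}{2w^{2}},\qquad|\Ric(\partial_{z},X)|\leq\frac{C\delta_{1}}{zw}.
\]
Hence $\Ric>0$ on $\Cc_{j}$ as well.

\textbf{Step 3.} We construct $(p,a)$ by cycles, each starting in case (a). All changes are made smoothly, with $|\dot p|\leq1/100$.

In the $j$-th cycle, first lower $p$ to $-1/10$ and hold it there. Then $w$ is a multiple of $z^{-1/10}$ and $h$ is a multiple of $z^{1/2}$. By holding long enough, we can place $\Nc_{j}$ in this stretch so that (i) and (ii) hold, and end the stretch with $w^{2}/z$ as small as we like.

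Next raise $p$ to $1/5$, lower $\gamma$ to $-1$, and raise $p$ to $3/5$. Hold these values for a time $\tau\geq0$, and then lower $p$ to $1/2$. Apart from the hold, these moves multiply $w^{2}/z$ by a fixed factor, and the hold multiplies it by $e^{\tau/5}$. So we can choose $\tau$ such that $w^{2}/z=1/(2k_{j})$ when $p$ reaches $1/2$. We call this point $Z_{j}$, and keep $p=1/2$ and $\gamma=-1$ on $\Cc_{j}$.

Finally, lower $p$ to $1/5$. With $p$ fixed, raise $\gamma$ to a positive value not exceeding $1/20$, and bring it back to $0$ exactly when $a$ returns to $1/2$. We are again in case (a), and the next cycle begins.

The metric is complete because $z$ is proper and $1$-Lipschitz.
\end{proof}

\section{The energy estimate. Proof of Theorem \ref{thmC}}\label{secen}

Let $g$ be the metric of Proposition \ref{promet}. Fix a normalized spherical harmonic $\Upsilon$ on $S^{q}$, with eigenvalue $\nu\geq0$. The functions $u(z,\omega)\Upsilon$ form a reducing subspace for $H$, and $L^{2}(M)$ is an orthogonal sum of such subspaces. So it suffices to work in one of them.

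The map $u\Upsilon\mapsto v=Wh^{q/2}u$ identifies this subspace with $L^{2}((0,\infty);L^{2}(S^{2}))$. Writing $L=-\Delta_{S^{2}}$, we have in this representation
\begin{equation}\label{reduced}
H=-\partial_{z}^{2}+A+Q,\qquad A=w^{-2}L_{\sigma}+\nu h^{-2},
\end{equation}
where
\[
L_{\sigma}=(1+\sigma\omega_{3})L(1+\sigma\omega_{3}),\qquad Q=\frac{\partial_{z}^{2}(Wh^{q/2})}{Wh^{q/2}}.
\]
The real function $Q$ is independent of $\omega$ outside the intervals $\Cc_{j}$. From now on a prime on $v$, or on an operator, means $\partial_{z}$. By (iii) and (iv),
\begin{equation}\label{basic}
|Q|\leq Cz^{-2}\quad(z\geq2),\qquad\int_{2}^{\infty}|v'|^{2}dz\leq C\left(\langle v,Hv\rangle+\|v\|^{2}\right).
\end{equation}

Fix $\lambda>0$, and let $j$ be a large index with $|\lambda-k_{j}^{2}|\leq\delta_{j}^{2}/4$. We write $k=k_{j}$, $\delta=\delta_{j}$ and
\[
I_{j}=[k^{2}-\delta^{2},k^{2}+\delta^{2}].
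\]
Let $\Hc_{j}$ be the range of $\one_{I_{j}}(H)$ in our subspace. Its elements are smooth, by elliptic regularity. We call $\phi\in\Hc_{j}$ \emph{admissible} if $\mu_{\phi}$ is absolutely continuous with density at most $1$. In this section, constants may depend on $n,\beta,\nu,\lambda$, but not on $j$.

Our goal is the following energy estimate.

\begin{pro}\label{proen}
Every admissible $\phi$ satisfies
\begin{equation}\label{energy}
\|\phi\|^{2}\leq C\delta^{3}+C\|\phi\|\,\|\one_{\{z\geq z_{j}\}}\phi\|.
\end{equation}
\end{pro}

\subsection{The multipliers}

Let $Y_{\ell}$ be the real normalized zonal harmonic of degree $\ell$ on $S^{2}$, positive at the north pole, and let $P_{\ell}$ be the orthogonal projection onto $\mathbb{C}Y_{\ell}$. Let $E_{0}\subset E$ be the spans of $Y_{0},Y_{1},Y_{2}$ and of $Y_{0},\dots,Y_{4}$, and let $P_{E}$ be the orthogonal projection onto $E$. Note that $L_{\sigma}E_{0}\subset E$.

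\begin{lem}\label{lemconv}
Let $\sigma=2\delta\beta(\delta s)\cos2s$. There is a smooth function $\psi:[0,1/\delta]\to E_{0}$, bounded together with its first two derivatives uniformly in $\delta$, such that
\[
|i\partial_{s}\psi-L_{\sigma}\psi|\leq C\delta^{2}.
\]
Moreover, $\psi=Y_{0}$ near $s=0$, and $\psi$ is a unimodular multiple of $Y_{1}$ near $s=1/\delta$.
\end{lem}

\begin{proof}
We have $L_{\sigma}=L+\sigma B+\sigma^{2}\omega_{3}L\omega_{3}$, with $B=\omega_{3}L+L\omega_{3}$. The recurrence for Legendre polynomials gives
\[
BY_{0}=b_{1}Y_{1},\qquad BY_{1}=b_{1}Y_{0}+b_{2}Y_{2},\qquad b_{1}=\frac{2}{\sqrt3},\quad b_{2}=\frac{16}{\sqrt{15}}.
\]
Let $\Theta(x)=b_{1}\int_{0}^{x}\beta$, so that $\Theta(1)=\pi/2$. Put $c_{0}=\cos\Theta$ and $c_{1}=-i\sin\Theta$. Then $ic_{0}'=b_{1}\beta c_{1}$ and $ic_{1}'=b_{1}\beta c_{0}$.

With $c_{0},c_{1},\beta$ evaluated at $\delta s$, let $\psi_{0}=c_{0}Y_{0}+c_{1}e^{-2is}Y_{1}$. Since $\sigma=\delta\beta(e^{2is}+e^{-2is})$,
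\[
(i\partial_{s}-L_{\sigma})\psi_{0}=-\delta\beta\left(b_{1}c_{1}e^{-4is}Y_{0}+b_{1}c_{0}e^{2is}Y_{1}+b_{2}c_{1}(1+e^{-4is})Y_{2}\right)+O(\delta^{2}).
\]
None of these terms is resonant, because $(i\partial_{s}-L)e^{-ims}Y_{\ell}=(m-\ell(\ell+1))e^{-ims}Y_{\ell}$. They are cancelled, up to $O(\delta^{2})$, by taking
\[
\psi=\psi_{0}+\delta\beta\left(\frac{b_{1}}{4}c_{1}e^{-4is}Y_{0}-\frac{b_{1}}{4}c_{0}e^{2is}Y_{1}-b_{2}c_{1}\Big(\frac16+\frac12e^{-4is}\Big)Y_{2}\right).
\]
The assertions at the endpoints hold because $\beta$ has compact support in $(0,1)$.
\end{proof}

For $z\in\Cc_{j}$, let $\Pi(z)y=(\psi,y)\psi$, with $\psi$ evaluated at $s=\log(z/Z_{j})$. Write $\Pi=S+iT$, where $S$ is real symmetric and $T$ is real antisymmetric. Since $w^{-2}=2k/z$, Lemma \ref{lemconv} gives $2ik\Pi'-[A,\Pi]=O(\delta^{2}/z)$. Taking imaginary and real parts,
\begin{equation}\label{transport}
2kS'-[A,T]=O(\delta^{2}/z),\qquad2kT'+[A,S]=O(\delta^{2}/z).
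\end{equation}

We extend $T$ by zero outside $\Cc_{j}$. To extend $S$, let $\xi$ be a smooth function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and set
\[
S(z)=\begin{cases}
P_{0}+\xi(z-z_{j})(1-P_{0})&\text{to the left of }\Cc_{j},\\
\xi(z-z_{j+1})P_{1}&\text{to the right of }\Cc_{j}.
\end{cases}
\]
Then $S$ and $T$ are smooth and uniformly bounded. We have $S=1$ for $z\leq z_{j}$ and $S=0$ for $z\geq z_{j+1}+1$. Outside $\Cc_{j}$, the operator $S$ commutes with $A$ and $Q$. We shall follow the evolution of
\[
\Kc(v)=\int_{0}^{\infty}\left((v,Sv)+k^{-1}\Re(v,Tv')\right)dz.
\]

\subsection{A priori estimates}

If $\phi$ is admissible and $\Lambda$ is a bounded linear functional on $\Hc_{j}$, then Plancherel's theorem gives
\begin{equation}\label{kato}
\int_{\R}|\Lambda(e^{-itH}\phi)|^{2}dt\leq2\pi\|\Lambda\|^{2};
\end{equation}
see \cite[Section XI.3, Lemma 1]{RS}. This provides bounds that are uniform in $z$. They play the role of the Morrey--Campanato estimate.

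\begin{lem}\label{lemap}
Let $\phi$ be admissible and $v=e^{-itH}\phi$. For every $z\in\Cc_{j}$,
\begin{align}
&\int_{\R}\left(|P_{E}v|^{2}+|P_{E}v'|^{2}\right)dt\leq C\delta^{2},\label{ap1}\\
&\int_{\R}|P_{E}(H-k^{2})v|^{2}dt\leq C\delta^{6},\qquad\int_{\R}|P_{E}Qv|^{2}dt\leq Cz^{-4}.\label{ap2}
\end{align}
If $y$ is a normalized spherical harmonic of degree $\ell\geq1$ on $S^{2}$ and $m\in\{j,j+1\}$, then
\begin{equation}\label{ap3}
\int_{\R}\int_{z_{m}}^{z_{m}+1}|(y,v)|\,|(y,v')|\,dz\,dt\leq C\delta^{3}\ell^{-3}.
\end{equation}
\end{lem}

\begin{proof}
\textbf{Step 1.} Let $v_{0}\in\Hc_{j}$ and $y\in L^{2}(S^{2})$ have norm one, and put $\alpha(z)=(y,v_{0}(z))$. By (\ref{basic}), $\alpha$ is bounded in $H^{1}(2,\infty)$. Hence
\begin{equation}\label{slice}
|\alpha(z)|\leq C\qquad(z\geq2).
\end{equation}
Applying this to the vectors $Q(z)Y_{\ell}$ with $\ell\leq4$, and using (\ref{kato}), we get the second bound in (\ref{ap2}).

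\textbf{Step 2.} Suppose now that $y\in E$. Given $z\in\Cc_{j}$, choose an interval $J\subset\Cc_{j}$ of length $\delta^{-2}$ that contains $z$. On $J$ we have $|(A+Q)y|\leq C\delta^{2}$, by (i) and (iii). Therefore
\[
\alpha''+k^{2}\alpha=((A+Q)y,v_{0})-(y,(H-k^{2})v_{0})
\]
has norm at most $C\delta^{2}$ in $L^{2}(J)$, and so at most $C\delta$ in $L^{1}(J)$.

The derivative of $e^{\mp ikz}(\alpha'\pm ik\alpha)$ is $e^{\mp ikz}(\alpha''+k^{2}\alpha)$. Thus $|\alpha'\pm ik\alpha|$ varies by at most $C\delta$ on $J$. Its mean square over $J$ is at most $C/|J|=C\delta^{2}$. It follows that
\[
|\alpha(z)|+|\alpha'(z)|\leq C\delta.
\]
With (\ref{kato}) this proves (\ref{ap1}). The first bound in (\ref{ap2}) follows because $\delta^{-2}(H-k^{2})\phi$ is also admissible.

\textbf{Step 3.} Let $y$ be as in (\ref{ap3}), and put $\alpha_{l}=(y,H^{l}v)$ for $l=0,1,2$. On $\Nc_{m}$ we have $w\leq\delta$ and
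\[
-\alpha_{l}''+\left(\ell(\ell+1)w^{-2}+\nu h^{-2}+Q\right)\alpha_{l}=\alpha_{l+1}\qquad(l=0,1).
\]
Let $J_{d}=[z_{m}-d,z_{m}+1+d]$, so that $J_{2}=\Nc_{m}$. Multiply the equation by $\bar\alpha_{l}$ times the square of a cutoff and integrate by parts. For $d=0,1$ this gives
\[
\int_{J_{d}}\left(|\alpha_{l}'|^{2}+\ell^{2}\delta^{-2}|\alpha_{l}|^{2}\right)dz\leq C\int_{J_{d+1}}\left(|\alpha_{l}|^{2}+|\alpha_{l+1}|^{2}\right)dz.
\]
Each $H^{l}\phi$ is a bounded multiple of an admissible vector. So (\ref{slice}) and (\ref{kato}) give $\int_{\R}\int_{J_{2}}|\alpha_{l}|^{2}\leq C$ for $l\leq2$. The case $d=1$ then yields $\int_{\R}\int_{J_{1}}|\alpha_{l}|^{2}\leq C\delta^{2}\ell^{-2}$ for $l\leq1$. The case $d=0$ yields
\[
\int_{\R}\int_{J_{0}}|\alpha_{0}'|^{2}\leq C\delta^{2}\ell^{-2},\qquad\int_{\R}\int_{J_{0}}|\alpha_{0}|^{2}\leq C\delta^{4}\ell^{-4},
\]
and (\ref{ap3}) follows by the Cauchy--Schwarz inequality.
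\end{proof}

\subsection{Proof of Proposition \ref{proen}}

Let $v=e^{-itH}\phi$. Add identity (\ref{sym}) to $k^{-1}$ times identity (\ref{anti}), and write $H=(H-k^{2})+k^{2}$ in the first term of the latter. Since $(v,T'v)$ is purely imaginary, we obtain
\[
\frac{d}{dt}\Kc(v)=\int_{0}^{\infty}(e_{1}+e_{2}+e_{3}+e_{4})\,dz,
\]
where
\begin{align*}
e_{1}&=k^{-1}\Im\big(v,(2kS'-[A,T])v'\big)+i\big(v,(2kT'+[A,S])v\big),\\
e_{2}&=k^{-1}\Im\Big((v',T''v)+\big(v,(AT'+\tfrac12\{A,T\}')v\big)\Big),\\
e_{3}&=-2k^{-1}\Im\big((H-k^{2})v,T'v\big),\\
e_{4}&=\Im\big(Qv,-2Sv+k^{-1}T'v-2k^{-1}Tv'\big).
\end{align*}

Outside $\Cc_{j}$, the only terms that do not vanish are
\[
2\xi'(z-z_{j})\Im\big(v,(1-P_{0})v'\big)\qquad\text{and}\qquad2\xi'(z-z_{j+1})\Im\big(v,P_{1}v'\big).
\]
Expand them in spherical harmonics. By (\ref{ap3}), their absolute values have integral in $(t,z)$ at most $C\delta^{3}\sum_{\ell\geq1}(2\ell+1)\ell^{-3}\leq C\delta^{3}$.

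On $\Cc_{j}$, the operators $S$, $T$, $AS$, $AT$, their adjoints and their derivatives map into $E$ and vanish on $E^{\perp}$. We have $T'=O(1/z)$ and $T''=O(1/z^{2})$. By (i), (iii) and (iv), the restrictions of $A$ and $zA'$ to $E_{0}$ are $O(\delta^{2})$. Together with (\ref{transport}), this shows that every operator appearing in $e_{1}$ and $e_{2}$ is $O(\delta^{2}/z)$. Hence (\ref{ap1}) and (\ref{ap2}) give, for $z\in\Cc_{j}$,
\[
\int_{\R}\left(|e_{1}|+|e_{2}|+|e_{3}|\right)dt\leq\frac{C\delta^{4}}{z},\qquad\int_{\R}|e_{4}|\,dt\leq\frac{C\delta}{z^{2}}.
\]
Since $\int_{\Cc_{j}}dz/z=1/\delta$ and $Z_{j}\geq\delta^{-3}$, we conclude that
\begin{equation}\label{variation}
\int_{\R}\left|\frac{d}{dt}\Kc(v)\right|dt\leq C\delta^{3}.
\end{equation}

As $t\to\infty$, $v(t)$ tends weakly to zero, by the Riemann--Lebesgue lemma, and it stays bounded in $H^{1}(M)$. By Rellich's theorem it tends to zero in $L^{2}_{loc}(M)$. Therefore $\Kc(v(t))\to0$, and (\ref{variation}) gives $|\Kc(\phi)|\leq C\delta^{3}$. Finally, $S=1$ and $T=0$ for $z\leq z_{j}$, so (\ref{basic}) implies
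\[
\left|\Kc(\phi)-\|\phi\|^{2}\right|\leq C\|\phi\|\,\|\one_{\{z\geq z_{j}\}}\phi\|.
\]
This proves (\ref{energy}).\qed

\subsection{Proof of Theorem \ref{thmC}}

Compactly supported functions are dense in our subspace. It is therefore enough to show that $\mu_{f}$ is singular for each such function $f$.

Suppose that it is not. After multiplying $f$ by a constant, we can find a Borel set $\Sigma\subset(0,\infty)$ of positive Lebesgue measure on which $\mu_{f}$ is absolutely continuous with $0<\mu_{f}'\leq1$. By the differentiation theorem for measures, there is $\lambda\in\Sigma$ such that, as $\varepsilon\to0$,
\begin{equation}\label{density}
\mu_{f}\big([\lambda-\varepsilon,\lambda+\varepsilon]\cap\Sigma\big)\geq c\varepsilon,\qquad
\mu_{f}\big([\lambda-\varepsilon,\lambda+\varepsilon]\setminus\Sigma\big)=o(\varepsilon).
\end{equation}
We let $j\to\infty$ along the indices that (\ref{cover}) provides for this $\lambda$.

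Choose $\chi\in C_{c}^{\infty}((-1,1))$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-1/2,1/2]$. Put $\chi_{j}(x)=\chi((x-k^{2})/\delta^{2})$ and
\[
\phi_{j}=\chi_{j}(H)\one_{\Sigma}(H)f.
\]
This vector is admissible. By (\ref{density}),
\begin{equation}\label{size}
c\delta^{2}\leq\|\phi_{j}\|^{2}\leq2\delta^{2},\qquad\|\phi_{j}-\chi_{j}(H)f\|=o(\delta).
\end{equation}

The even function $G_{j}(s)=\chi_{j}(s^{2})$ satisfies $\|G_{j}'''\|_{L^{1}}\leq C\delta^{-4}$, so $|\widehat{G}_{j}(t)|\leq C\delta^{-4}|t|^{-3}$. We write
\[
\chi_{j}(H)f=\frac{1}{2\pi}\int_{\R}\widehat{G}_{j}(t)\cos(t\sqrt H)f\,dt.
\]
For large $j$, the function $f$ is supported in $\{z<z_{j}/2\}$. By finite propagation speed \cite{CGT}, $\cos(t\sqrt H)f$ then vanishes on $\{z\geq z_{j}\}$ for $|t|\leq z_{j}/2$. Since $z_{j}\geq\delta^{-3}$,
\[
\|\one_{\{z\geq z_{j}\}}\chi_{j}(H)f\|\leq C\delta^{-4}z_{j}^{-2}\|f\|\leq C\delta^{2}\|f\|.
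\]
With (\ref{size}), this gives $\|\one_{\{z\geq z_{j}\}}\phi_{j}\|=o(\delta)$. Proposition \ref{proen} now yields $c\delta^{2}\leq C\delta^{3}+o(\delta^{2})$, which is false for large $j$.

Hence $H$ has no absolutely continuous spectrum. That $\sigma(H)=[0,\infty)$ follows from $\Ric>0$ and the theorem of Wang \cite{W}.\qed

\section{Appendix}

We prove here the multiplier identities used above. The first is the Sommerfeld square of \cite{PV}, \cite{Z}, written for a complex frequency and an exponential weight.

\begin{lem}
Let $M$ be complete and let $\rho$ be a bounded real Lipschitz function. Let $u\in H^{1}(M)$ solve (\ref{helm}), with $f\in L^{2}(M)$ and $\Im\zeta=\kappa+\eta$. Then
\begin{multline}\label{square}
\eta\int e^{2\kappa\rho}\left(|\nabla u|^{2}+|\zeta u|^{2}\right)
+\kappa\int e^{2\kappa\rho}\left(|\nabla u-i\zeta u\nabla\rho|^{2}+(1-|\nabla\rho|^{2})|\zeta u|^{2}\right)\\
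=\Re\left(i\bar\zeta\int e^{2\kappa\rho}f\bar u\right).
\end{multline}
\end{lem}

\begin{proof}
Multiply (\ref{helm}) by $i\bar\zeta e^{2\kappa\rho}\bar u$, integrate by parts and take the real part. The left side becomes
\[
\int e^{2\kappa\rho}\left(\Im\zeta\left(|\nabla u|^{2}+|\zeta u|^{2}\right)+2\kappa\Re\left(i\bar\zeta\bar u\,\nabla\rho\cdot\nabla u\right)\right).
\]
Expanding the square in (\ref{square}) gives the same expression.
\end{proof}

The other two identities concern the operator (\ref{reduced}).

\begin{lem}
Let $S$ and $T$ be the multipliers of Section \ref{secen}, let $\phi\in\Hc_{j}$, and let $v=e^{-itH}\phi$. With all integrals taken in $z$,
\begin{equation}\label{sym}
\frac{d}{dt}\int(v,Sv)=\int\Big(2\Im(v,S'v')+i(v,[A,S]v)-2\Im(Qv,Sv)\Big)
\end{equation}
and
\begin{multline}\label{anti}
\frac{d}{dt}\Re\int(v,Tv')=\Im\int\Big(-2(Hv,T'v)-(v,[A,T]v')+(v',T''v)\\
+\big(v,(AT'+\tfrac12\{A,T\}')v\big)+(Qv,T'v-2Tv')\Big).
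\end{multline}
\end{lem}

\begin{proof}
The left side of (\ref{sym}) equals $-2\Im\int(Hv,Sv)$. Insert (\ref{reduced}) and integrate by parts once. There is no contribution from $z=0$: near that set $S=1$, and the computation is Green's formula on $M$. This proves (\ref{sym}).

Since $T$ is antisymmetric and compactly supported, the left side of (\ref{anti}) equals
\begin{equation}\label{start}
-\Im\int(Hv,2Tv'+T'v).
\end{equation}
For any compactly supported antisymmetric $B(z)$ and any smooth $x(z)$, integrating the derivative of $(x,Bx)$ gives
\begin{equation}\label{parts}
2\Im\int(x',Bx)=2\Im\int(x,Bx')=-\Im\int(x,B'x).
\end{equation}
Take $x=v'$ and $B=T$, and integrate by parts once more. Since $v''=(A+Q-H)v$,
\[
2\Im\int(v'',Tv')=\Im\int\Big(\big((A+Q-H)v,T'v\big)+(v',T''v)\Big).
\]
Next write $2AT=[A,T]+\{A,T\}$, and use (\ref{parts}) with $x=v$ and $B=\{A,T\}$:
\[
-2\Im\int(Av,Tv')=\Im\int\Big(-(v,[A,T]v')+\tfrac12(v,\{A,T\}'v)\Big).
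\]
Substituting $Hv=-v''+Av+Qv$ in the first term of (\ref{start}) and using the last two formulas, we obtain (\ref{anti}).
\end{proof}

\end{document}
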